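\documentclass[11pt]{amsart}
\usepackage[margin=26mm]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Branched coverings of 4-manifolds and the smoothing problem for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
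We show that a closed oriented topological 4-manifold is a branched cover of the 4-sphere along a locally flat surface if and only if its Kirby--Siebenmann invariant vanishes. Thus the smoothing problem for surfaces in $S^4$ contains the smoothing problem for closed oriented 4-manifolds. More generally, a $\pi_1$-surjective map $M\to N$ of degree $d\ge5$ between closed oriented 4-manifolds is homotopic to a simple branched covering along a locally flat surface if and only if $\ks(M)=d\,\ks(N)$. For smooth manifolds the surface can be chosen smooth, which extends a theorem of Edmonds to dimension four. The bound on the degree is optimal.
\end{abstract}

\maketitle

\section{Introduction and main results}

Freedman's theory produces locally flat surfaces in smooth 4-manifolds, and gauge theory shows that many of them are not \emph{smoothable}, that is, not topologically isotopic to a smooth surface. Cha and Kim~\cite{CK} point to this failure as the origin of the known differences between the topological and smooth categories. They prove that a locally flat oriented surface is smoothable if it has a smooth geometric dual, and that it always becomes smoothable after the ambient manifold is stabilized by copies of $S^2\times S^2$.

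In this paper we ask how much of the difference between the two categories is carried by surfaces. We show that closed surfaces in the standard 4-sphere already carry the whole existence problem for smooth structures on closed oriented 4-manifolds, apart from the Kirby--Siebenmann invariant $\ks\in\Z/2$.

\begin{corollaryalpha}\label{cor:sphere}
For a closed oriented topological 4-manifold $M$, the following are equivalent.
\begin{enumerate}
\item $\ks(M)=0$.
\item $M$ is a branched cover of $S^4$ along a locally flat surface.
\item $M$ is a simple 5-fold branched cover of $S^4$ along a locally flat surface.
\end{enumerate}
Moreover, $M$ is smoothable if and only if the surface in \textup{(3)} can be chosen smooth.
\end{corollaryalpha}

The smooth case is due to Iori and Piergallini~\cite{IP}, building on~\cite{P}. For topological manifolds, Piergallini and Zuddas~\cite{PZ19} obtained branched coverings of $S^4$ which may be wild at one point. Corollary~\ref{cor:sphere} determines when wildness can be avoided. Conway and Galvin~\cite{CG} constructed non-smoothable surfaces in $S^4$, for which the double branched covers with definite non-diagonalizable forms serve as the model. By Corollary~\ref{cor:sphere}, \emph{every} non-smoothable closed oriented 4-manifold with $\ks=0$ comes from a non-smoothable surface in $S^4$, whatever its fundamental group or intersection form.

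In the simply connected case, the uniqueness problem is carried by surfaces as well.

\begin{corollaryalpha}\label{cor:exotic}
Let $X_0$ and $X_1$ be closed simply connected smooth 4-manifolds related by an orientation preserving homeomorphism. Then there are smooth simple 5-fold coverings $X_i\to S^4$, branched along smooth surfaces $F_i$, and a topological ambient isotopy of $S^4$ which carries $F_0$ to $F_1$ and the first monodromy to the second.
\end{corollaryalpha}

We use the following conventions. Ambient manifolds are oriented, and 4-manifolds are connected unless stated otherwise. Branch surfaces may be nonorientable or disconnected. Topological submanifolds are locally flat. A $d$-fold \emph{branched covering} $p\colon M\to N$ along a surface $F$ is an orientation preserving $d$-sheeted covering over $N\sm F$, which over small neighborhoods of points of $F$ is a disjoint union of maps $(z,w)\mapsto(z,w^n)$ of~$\C^2$. It is \emph{simple} if, over each such neighborhood, one exponent is $2$ and the others are~$1$. The same terms are used in lower dimensions. Smooth and PL manifolds, and their locally flat submanifolds, are interchangeable in dimensions at most four, and we quote PL results in smooth form.

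\subsection{Branched coverings of topological 4-manifolds}

Corollary~\ref{cor:sphere} is a special case of our main result, in which both the target and the homotopy class are arbitrary.

\begin{theoremalpha}[Topological branched covering theorem]\label{thm:top}
Let $f\colon M\to N$ be a map of degree $d\ge5$ between closed topological 4-manifolds which is surjective on $\pi_1$. Then $f$ is homotopic to a simple branched covering along a locally flat surface if and only if $\ks(M)=d\,\ks(N)$.
\end{theoremalpha}

Any map of nonzero degree lifts to a $\pi_1$-surjective map into a finite cover of the target, so the substantial hypothesis is the one on the degree.

By work of Quinn, a topological 4-manifold is smoothable away from a point. The difficulty is that a singular point in one sheet of a covering must be matched by the same singularity in the base and in all other sheets. We show that the singularity left over in $M$ can be chosen so that it also occurs as the only singularity of a smoothing of~$S^4$. It can then be copied to the base and to the other sheets by connected sum, without changing any homeomorphism type. This step uses Casson's construction of large exotic $\R^4$'s. What remains is a smooth problem, relative to the boundary, over a target whose topology we cannot control. So even for $N=S^4$, we need a smooth theorem for arbitrary targets.

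\subsection{Branched coverings of smooth 4-manifolds}

Edmonds~\cite{Ed} proved that a $\pi_1$-surjective map of degree at least three between closed oriented 3-manifolds is homotopic to a branched covering. The following is the analog in dimension four. Its relative version is Theorem~\ref{thm:rel}.

\begin{theoremalpha}[Smooth branched covering theorem]\label{thm:smooth}
A $\pi_1$-surjective map of degree $d\ge5$ between closed smooth 4-manifolds is homotopic to a smooth simple branched covering along a smoothly embedded surface.
\end{theoremalpha}

Earlier existence results concern special targets. Piergallini and Zuddas~\cite{PZ21} treat $\CP^2$ and other basic manifolds. Bais, Piergallini and Zuddas~\cite{BPZ} characterize, by intersection forms, the covers of a target which has a handle decomposition without 1- and 3-handles.

We build the covering one handle at a time, as Edmonds does, using extension theorems of Berstein--Edmonds~\cite{BE79} and Piergallini--Zuddas~\cite{PZ19}. Over the last handle, the covering of the attaching sphere has to be ribbon fillable. We deduce this from the existence of the covering over the rest of the manifold, by the Hurewicz theorem for a classifying space.

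The degree bound cannot be lowered.

\begin{theoremalpha}\label{thm:sharp}
There is a degree four map $T^4\#2\CP^2\to\CP^2$ which is not homotopic to a simple branched covering along a locally flat surface.
\end{theoremalpha}

In degrees at most three, maps $T^4\to S^4$ are counterexamples by~\cite{BE78}.

\subsection{Applications}

Cha and Kim propose to study the number of stabilizations needed to smooth a given surface. Zhang~\cite{Zh} showed that this number is unbounded for surfaces in~$\CP^2$. It is unbounded in every closed smooth 4-manifold, including~$S^4$.

\begin{corollaryalpha}\label{cor:stab}
For every closed smooth 4-manifold $N$ and every $k\ge0$, there is a locally flat surface in $N$ which is not smoothable in $N\#k(S^2\times S^2)$.
\end{corollaryalpha}

For simply connected targets, the existence of a covering becomes a question about forms. The smooth case below removes the hypothesis on handles from~\cite{BPZ} in degrees at least five.

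\begin{corollaryalpha}\label{cor:forms}
Let $M$ and $N$ be closed topological 4-manifolds with $N$ simply connected, and let $d\ge5$. Then $M$ is a simple $d$-fold branched cover of $N$ if and only if $\ks(M)=d\,\ks(N)$ and some homomorphism $H^2(N)\to H^2(M)$ multiplies the intersection form by~$d$. If $M$ and $N$ are smooth, the covering can be chosen smooth.
\end{corollaryalpha}

Our construction does not control the orientability or the number of components of the branch surface. In particular, it says nothing about smoothing connected orientable surfaces in~$S^4$. It also does not decide whether four sheets suffice in Corollary~\ref{cor:sphere}, a question raised for smooth manifolds in~\cite{IP}.

Section~\ref{sec:ribbon} proves the filling criterion. Theorems~\ref{thm:smooth}, \ref{thm:top} and~\ref{thm:sharp} are proved in Sections~\ref{sec:smooth}, \ref{sec:top} and~\ref{sec:sharp}, respectively. The corollaries are proved in Section~\ref{sec:cor}.

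\section{Ribbon fillings of branched coverings}\label{sec:ribbon}

In this section everything is smooth and $d\ge4$. A simple $d$-fold branched covering of a compact manifold $X$ is determined by its branch set $F$ and its monodromy $\pi_1(X\sm F)\to\fS_d$, which sends meridians to transpositions. If $X$ is simply connected and the total space is connected, then the image is transitive and generated by transpositions, so the monodromy is surjective.

Following~\cite{PZ19}, a simple branched covering of $S^3$ is called \emph{ribbon fillable} if it extends to a simple covering of $D^4$ branched along a ribbon surface. This means a neatly embedded surface on which the radius function has no interior local maximum. No condition is placed on the total space of the extension.

\begin{theorem}\label{thm:fill}
Let $X$ be a compact 4-manifold with $\partial X=S^3\sqcup Y$. Suppose that a simple $d$-fold branched covering of $X$ is a trivial covering over $Y$, and that its restriction $b$ over $S^3$ has connected total space. Then $b$ is ribbon fillable.
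\end{theorem}

We use a classifying space of the kind introduced by Brand~\cite{Br}. Let $Z=BO(2)\times B\fS_{d-2}$, and let $\eta$ be the universal plane bundle over~$Z$. Let $\xi$ be the plane bundle whose circle bundle is $S(\xi)=S(\eta)/{\pm1}$. The disjoint union of $S(\eta)$ and the pullback of the universal $(d-2)$-sheeted covering is a $d$-sheeted covering of $S(\xi)$. Let $g\colon S(\xi)\to B\fS_d$ classify it, and put
\[
\cB=D(\xi)\cup_g B\fS_d .
\]
The covering of $B\fS_d$ extends over $\cB$, with simple branching along the zero section~$Z$.

A map $X\to\cB$ transverse to $Z$ therefore pulls back a simple branched covering of~$X$. Conversely, every simple branched covering arises in this way. Indeed, the normal bundle of the ramification locus and the $d-2$ unramified sheets define a map $F\to Z$. This gives a map from a tubular neighborhood of $F$ to $D(\xi)$, and the covering of the exterior of $F$ extends it by a map to~$B\fS_d$.

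\begin{lemma}\label{lem:2conn}
The space $\cB$ is 2-connected.
\end{lemma}

\begin{proof}
The fiber circle of $S(\xi)$ maps to a transposition. By van Kampen's theorem, $\pi_1(\cB)$ is the quotient of $\fS_d$ by the normal closure of a transposition, so it is trivial. Consider the exact sequence
\[
H_2(B\fS_d)\to H_2(\cB)\to H_2(\cB,B\fS_d)\to H_1(B\fS_d).
\]
Since $\xi$ is nonorientable, the Thom isomorphism gives $H_2(\cB,B\fS_d)\cong\Z/2$, generated by a fiber disk. Its boundary generates $H_1(B\fS_d)\cong\Z/2$. So the first map is surjective.

By Schur's computation, $H_2(B\fS_d)\cong\Z/2$ is generated by the torus associated with the commuting transpositions $(12)$ and $(34)$. This torus bounds in $\cB$: it is the boundary of the restriction of $D(\xi)$ to a loop in $*\times B\fS_{d-2}$ representing a transposition. Hence $H_2(\cB)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
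Let $c\colon X\to\cB$ classify the covering. On each component of $Y$, the map $c$ classifies a trivial covering and is null-homotopic. It follows that $c_*[S^3]=0$ in $H_3(\cB)$. By Lemma~\ref{lem:2conn} and the Hurewicz theorem, $c|_{S^3}$ is null-homotopic. Make a null-homotopy transverse to $Z$, rel boundary. This extends $b$ to a simple covering of $D^4$, branched along a neatly embedded surface $F$ whose boundary is the branch link $L$ of~$b$.

We may assume that the radius is a Morse function on $F$ and that $F$ is a product near~$S^3$. It remains to remove the local maxima. Push them outward along disjoint, radially increasing arcs, which miss the rest of $F$ by general position. Just below the maxima, the cross-section of $F$ is now $L\sqcup U$, where $U$ is a union of small circles bounding disjoint disks in the complement of~$L$.

The monodromy of $b$ is surjective, and all transpositions are conjugate. So each component of $U$ can be joined to $L$ by an arc, with interior disjoint from these disks, along which the meridians at the two ends have the same monodromy. Instead of capping off $U$, attach bands along these arcs. Each band identifies two meridians up to inversion, so the monodromy extends to the complement of the new surface. The band sum of $L$ with $U$ is isotopic to $L$, with the same monodromy. The new surface has no local maximum, so it gives a ribbon filling of~$b$.
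\end{proof}

\section{Smooth branched coverings: proof of Theorem~\ref{thm:smooth}}\label{sec:smooth}

We prove the following relative version.

\begin{theorem}\label{thm:rel}
Let $f\colon(M,\partial M)\to(N,\partial N)$ be a $\pi_1$-surjective map of degree $d\ge5$ between compact smooth 4-manifolds. Suppose that $\partial M\to\partial N$ is a smooth, orientation preserving, trivial $d$-sheeted covering. Then $f$ is homotopic rel $\partial M$ to a smooth simple branched covering along a closed surface in $\inte N$.
\end{theorem}

The boundary may be empty or disconnected.

\subsection{Extension and ambient surgery}

We need the following results on extending a covering over a disk.

\begin{theorem}\label{thm:ext}
Let $V$ be a compact connected oriented smooth $k$-manifold, and let $b\colon\partial V\to S^{k-1}$ be a simple $d$-fold branched covering, $d\ge5$. Then $b$ extends to a simple branched covering $V\to D^k$, with neatly embedded branch set, in each of the following cases.
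\begin{enumerate}
\item $k=2$. Here $b$ is an ordinary covering.
\item $k=3$ and $\partial V$ is connected \cite[Theorem~6.3]{BE79}.
\item $k=4$, $\partial V$ is connected, and $b$ is ribbon fillable \cite[Theorem~1.2]{PZ19}.
\end{enumerate}
\end{theorem}

Case (1) is classical. If $V$ has genus $h$ and $c$ boundary components, write the monodromy of $b$ as a product of $d+c-2$ transpositions generating $\fS_d$, and append $h$ pairs of equal transpositions. The resulting cover of $D^2$ is diffeomorphic to $V$ rel boundary.

We also recall ambient surgery, in the form that we use. Let $f\colon(M',\partial M')\to(N',\partial N')$ be a map of compact 4-manifolds. Let $\Delta\subset N'$ be a disjoint union of neat $k$-disks, $1\le k\le3$, with tubular neighborhood $\Delta\times D^{4-k}$. Say that $f$ is \emph{standard over $\Delta$} if $V=f^{-1}(\Delta)$ is a neat $k$-submanifold, the preimage of $\Delta\times D^{4-k}$ is a tubular neighborhood $V\times D^{4-k}$, and $f=f|_V\times\mathrm{id}$ there. Then $f$ restricts to a map $M''\to N''$ between the exteriors of $V$ and~$\Delta$.

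\begin{lemma}\label{lem:surgery}
Let $f$ be standard over $\Delta$, let $V_1\ne V_2$ be components of $V$ over the same disk $\Delta_1$, and let $v\in\partial D^{4-k}$. Suppose that $\alpha$ is a neat arc in $M''$ from $\inte V_1\times v$ to $\inte V_2\times v$, and that $f\circ\alpha$ is homotopic in $N''$, rel endpoints, to a path in $\Delta_1\times v$. Then $f$ is homotopic rel $\partial M'$ to a map, standard over $\Delta$, for which $V_1\sqcup V_2$ is replaced by $V_1\#V_2$ and the other components of $V$ are unchanged. The homotopy is supported near $\alpha\cup(V\times D^{4-k})$.
\end{lemma}

\begin{proof}
Extend $\alpha$ radially so that it ends on $V_1$ and~$V_2$. By a homotopy supported near $\alpha$ which creates no new preimages of $\Delta$, arrange that $f$ sends the interior of $\alpha$ into $\Delta_1\times(0,1]v$. We may also arrange that, in coordinates $(s,x,y)\in\R\times\R^k\times\R^{3-k}$ near $\alpha$, the normal component of $f$ is $(g(s),y)$. Here $g$ is positive on the interior of $\alpha$ and has simple zeros at its ends. The $y$-directions prescribed at the two ends can be joined along $\alpha$, since the space of $(3-k)$-frames in $\R^3$ is connected.

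Now lower the first normal coordinate near $\alpha$ until it is negative along~$\alpha$. This removes two $k$-disks from the preimage of $\Delta$ and adds a tube $\alpha\times S^{k-1}$. Finally, make the map standard over a thinner neighborhood of~$\Delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rel}}

If $N$ is closed, Hopf's theorem on the degree (see~\cite{Ep}) lets us assume that $f$ is a trivial $d$-sheeted covering over a ball. Remove this ball and its preimage. So we may assume that $\partial N\ne\emptyset$.

Choose a handle decomposition of $N$ built on a collar $N_0$ of $\partial N$, with no 0-handle, at least one 2-handle, and exactly one 4-handle. Let $N_k$ be the union of $N_0$ and the handles of index at most~$k$. Let $N_k'$ be the closure of its complement. Then $N_2'$ is a 1-handlebody. Let $K$ be a wedge of circles, possibly a point, which is a spine of~$N_2'$. The map $\pi_1(K)\to\pi_1(N_k')$ is surjective for $k=0,1,2$.

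We deform $f$ successively so that the following holds for $k=0,1,2,3$.
\begin{itemize}[leftmargin=3.5em]
\item[$(*)_k$] $M$ is the union of codimension zero submanifolds $M_k$ and $M_k'$ meeting along $\partial M_k'$. The map $f$ restricts to a simple $d$-fold branched covering $M_k\to N_k$, unbranched if $k\le1$. The manifold $M_k'$ is connected and $f(M_k')\subset N_k'$.
\end{itemize}

Collars give $(*)_0$. Since $f$ is $\pi_1$-surjective, we can also embed a wedge of circles $\Gamma$ in $\inte M_0'$ and homotope $f$ so that it maps $\Gamma$ homeomorphically onto~$K$. We leave $f$ unchanged on $\Gamma$ in Steps 1 and~2. This keeps all the maps between exteriors in those steps surjective on~$\pi_1$.

Each step has the same outline. Let $\Delta\subset N_{k-1}'$ be the union of the cores of the $k$-handles, with $\partial\Delta$ transverse to the branch set. Over a thin neighborhood of $\partial\Delta$, the covering is a product. So after thinning the handles, we can make $f|_{M_{k-1}'}$ standard over $\Delta$ by a homotopy rel boundary. We then improve $V=f^{-1}(\Delta)$ using Lemma~\ref{lem:surgery}, and replace $f|_V$ by a branched covering $V\to\Delta$ with the same boundary values. The components of $\Delta$ are contractible, so this replacement is a homotopy rel~$\partial V$. Its product with $D^{4-k}$ extends over a collar in the exterior of $V$, with values in~$N_k'$. We take $M_k=M_{k-1}\cup(V\times D^{4-k})$.

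\subsubsection*{Step 1: the 1-handles}
Here $V$ is a 1-manifold. Its exterior is connected and contains $\Gamma$, so it surjects on $\pi_1(N_1')$. Given two components of $V$ over the same core, join them by an arc in the exterior. After composing the arc with a suitable loop, it satisfies the hypothesis of Lemma~\ref{lem:surgery}. By general position it is embedded and misses~$\Gamma$.

Use the lemma to join every circle of $V$ to an arc of~$V$. Then $V$ consists of $d$ arcs over each core. The covering $M_0\to N_0$ preserves orientation, so each arc runs from a preimage of the initial point of the core to a preimage of its terminal point. Replace $f|_V$ by a trivial covering. This gives $(*)_1$.

\subsubsection*{Step 2: the 2-handles}
Now $V$ is an oriented surface. Its exterior is again connected and surjects on $\pi_1(N_2')$. As in Step~1, Lemma~\ref{lem:surgery} makes the preimage of each core connected. Theorem~\ref{thm:ext}(1) then gives $(*)_2$.

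We record two consequences. First, $\pi_1(M_2')\to\pi_1(N_2')$ is surjective, since $\Gamma\subset M_2'$. Second, the covering of the connected 3-manifold $\partial N_2'$ has a nonempty branch link $L$ and surjective monodromy. Indeed, $\partial N_2'$ contains a parallel copy of the core of a 2-handle, and the preimage of this disk is connected.

\subsubsection*{Step 3: the 3-handles}
Let $\Delta_1,\ldots,\Delta_r\subset N_2'$ be the cores. We first arrange that each sphere $\partial\Delta_i$ has connected preimage. Fix a point of $\partial\Delta_i\sm L$ and a transposition $\tau$ of the sheets over it. Since the monodromy is surjective, there is an arc from $L$ to this point along which the meridian has monodromy~$\tau$. A finger move of $L$ along the arc creates branch points on $\partial\Delta_i$ with monodromy~$\tau$. Do this for every $i$ and for a set of transpositions generating $\fS_d$, keeping later fingers away from the branch points already created. We realize these moves by the inverse isotopy of the cores, supported in a collar of~$\partial N_2'$.

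Now make $f|_{M_2'}$ standard over $\Delta$, rel boundary, in such a way that $V$ has as few components as possible. We claim that each $V_i=f^{-1}(\Delta_i)$ is connected and that the exterior of $V$ is connected. The argument is Stallings' folding of graphs~\cite{St}.

Let $G$ be the connected graph dual to $V$ in~$M_2'$. The map $f$ induces a map $G\to K$ which sends edges to edges and is surjective on~$\pi_1$. Suppose that it is not locally injective. Then two distinct components of some $V_i$ are adjacent to the same component of the exterior, on the same side. Join them by an arc in that component. The arc maps into the 4-ball $N_3'$, so Lemma~\ref{lem:surgery} applies and reduces the number of components of~$V$. This contradicts minimality.

So $G\to K$ is an immersion. Let $u$ be the base vertex of~$G$. Each circle of $K$ is represented by the image of a reduced loop at~$u$. An immersion takes reduced loops to reduced loops, so this loop is a single edge. Local injectivity leaves no room for other edges at~$u$. Hence $G\cong K$, which proves the claim.

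Both $V_i$ and $\partial V_i$ are now connected. Theorem~\ref{thm:ext}(2) gives $(*)_3$.

\subsubsection*{Step 4: the 4-handle}
The manifold $W=M_3'$ is connected, and $N_3'=D^4$. The total space of the covering $b\colon\partial W\to S^3$ is connected as well. Indeed, $S^3$ contains a parallel copy of the core of a 3-handle, or of a 2-handle if $r=0$, and this copy has connected preimage.

Apply Theorem~\ref{thm:fill} to the covering $M_3\to N_3$, with $Y=\partial N$. It shows that $b$ is ribbon fillable. By Theorem~\ref{thm:ext}(3), $b$ extends to a simple branched covering $W\to D^4$. This map is homotopic rel boundary to $f|_W$, since $D^4$ is contractible. This completes the proofs of Theorems~\ref{thm:rel} and~\ref{thm:smooth}. \qed

\section{Topological branched coverings: proof of Theorem~\ref{thm:top}}\label{sec:top}

We use the following standard facts from \cite[Chapters 8--10]{FQ}; see also~\cite{FNOP}.
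\begin{itemize}
\item A connected 4-manifold is smoothable in the complement of an interior point.
\item The invariant $\ks$ of a compact 4-manifold vanishes on smoothable manifolds. It is additive under gluing along boundary components and is multiplied by the degree under finite coverings.
\item If $W$ is compact and $\ks(W)=0$, then $W\#k(S^2\times S^2)$ is smoothable for some~$k$.
\item Locally flat surfaces have normal bundles.
\item The oriented connected sum is well defined. In particular, a connected sum of smoothable manifolds is smoothable.
\end{itemize}

\subsection{Copying a singularity}

Let $D$ be a topological 4-ball. A \emph{plug} in $D$ is a compact codimension zero submanifold $C\subset\inte D$, possibly disconnected, such that $D\sm\inte C$ is connected. Regard $D$ as a hemisphere of $S^4$, and write $E_C=S^4\sm\inte C$. If $D$ lies in the interior of a 4-manifold $W$, then
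\begin{equation}\label{eq:sum}
W\sm\inte C\cong W\#E_C .
\end{equation}

\begin{lemma}\label{lem:plug}
Let $W$ be a compact topological 4-manifold and $D\subset\inte W$ a ball.
\begin{enumerate}
\item There is a plug $C\subset D$ such that $W\sm\inte C$ is smoothable.
\item If $\ks(W)=0$, then $C$ can be chosen so that $E_C$ is smoothable too.
\end{enumerate}
\end{lemma}

Write $P_k=\#k(S^2\times S^2)$. For (2) we need the following result of Casson and Freedman.

\begin{theorem}[{\cite{Ca}, \cite[Theorems~1.1 and~3.1]{F}}]\label{thm:casson}
Let $U$ be a simply connected smooth 4-manifold without boundary whose intersection form is a sum of $k$ hyperbolic planes. Then there are an open subset $O\subset U$, homeomorphic to $P_k\sm\{\mathrm{pt}\}$, and an orientation preserving smooth embedding $O\hookrightarrow P_k$, such that $O\hookrightarrow U$ and $O\hookrightarrow P_k$ are isomorphisms on~$H_2$.
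\end{theorem}

The set $O$ is the interior of a 0-handle with Casson handles attached along $k$ Hopf links. It embeds in $P_k$ because a Casson handle embeds in a standard 2-handle. The proof of (2) follows the usual construction of large exotic $\R^4$'s from this theorem \cite[Section~9.4]{GS}.

\begin{proof}[Proof of Lemma~\ref{lem:plug}]
(1) Smooth the complement of a point of $\inte D$. Choose a compact connected smooth codimension zero submanifold containing a neighborhood of $W\sm\inte D$, and let $C$ be the closure of its complement.

(2) Let $P_k^\circ$ be $P_k$ with an open ball removed. For some $k\ge1$, the manifold
\[
W^+=(W\sm\inte D)\cup P_k^\circ
\]
is smoothable. Fix a smoothing, and apply Theorem~\ref{thm:casson} to the open subset $U=\inte P_k^\circ$ of~$W^+$. We obtain an open manifold $O$ which is smoothly embedded in both $W^+$ and~$P_k$.

Choose a topological copy $Q\subset O$ of $P_k^\circ$ such that $O\sm\inte Q\cong S^3\times[0,\infty)$. For a manifold $X$ containing $Q$ in its interior, let $X^\flat$ be the result of replacing $Q$ by a 4-ball. Then $O^\flat\cong\R^4$. The manifolds $(P_k^\circ)^\flat$ and $P_k^\flat$ are simply connected, by van Kampen's theorem, and have $H_2=0$. By Freedman's theorem, they are a 4-ball and a 4-sphere. Identify $(P_k^\circ)^\flat$ with $D$ rel boundary, so that $(W^+)^\flat=W$.

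Choose a compact smooth codimension zero submanifold $T\subset O$ containing $Q$ in its interior. Since $O$ has one end, we may enlarge $T$ so that $O\sm T$ is connected. Then $C=T^\flat$ is a plug in $D$, and
\[
W\sm\inte C=W^+\sm\inte T
\]
is smoothable. The manifold $P_k^\flat\sm\inte C=P_k\sm\inte T$ is smoothable for the same reason.

It remains to identify the latter manifold with~$E_C$. We have two orientation preserving embeddings of $O^\flat\cong\R^4$ in a 4-sphere, namely $O^\flat\subset D\subset S^4$ and $O^\flat\subset P_k^\flat$. Choose a round ball in $O^\flat$ containing~$C$. By the topological Schoenflies theorem, its exterior is a ball in both spheres. By coning, the identity of the round ball extends to a homeomorphism $S^4\to P_k^\flat$. This takes $E_C$ to $P_k^\flat\sm\inte C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:top}}

Suppose first that $p\colon M\to N$ is a $d$-fold branched covering, simple or not, along a locally flat surface~$F$. Let $\nu$ be a normal disk bundle of $F$, and let $E=N\sm\inte\nu$. Both $\nu$ and $p^{-1}(\nu)$ are disk bundles over surfaces, so they are smoothable. Hence
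\begin{equation}\label{eq:ks}
\ks(M)=\ks(p^{-1}(E))=d\,\ks(E)=d\,\ks(N).
\end{equation}

Conversely, suppose that $\ks(M)=d\,\ks(N)$. By Hopf's theorem on the degree, proved for topological manifolds in~\cite{Ep}, we may assume that there is a ball $B\subset N$ whose preimage consists of $d$ balls, each mapped homeomorphically onto~$B$. These homeomorphisms preserve orientation. Choose disjoint balls $B_0,B_1\subset\inte B$.

By Lemma~\ref{lem:plug}(1), there is a plug $C_0\subset B_0$ such that $N\sm\inte C_0$ is smoothable. Then $\ks(C_0)=\ks(N)$, where we sum over the components of~$C_0$. So the manifold $W=M\sm f^{-1}(\inte C_0)$ satisfies
\[
\ks(W)=\ks(M)-d\,\ks(N)=0 .
\]
Let $D\subset W$ be one component of $f^{-1}(B_1)$. By Lemma~\ref{lem:plug}(2), there is a plug $C\subset D$ such that $W\sm\inte C$ and $E_C$ are both smoothable. Put
\[
N_*=N\sm\inte\bigl(C_0\cup f(C)\bigr),\qquad M_*=f^{-1}(N_*).
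\]
These manifolds are compact and connected. By~\eqref{eq:sum},
\[
N_*\cong(N\sm\inte C_0)\#E_C,\qquad M_*\cong(W\sm\inte C)\#(d-1)E_C .
\]
So both are smoothable. Fix smoothings. Homeomorphisms of 3-manifolds are isotopic to diffeomorphisms. Therefore, after changing the smoothing of $M_*$ by a homeomorphism supported in a collar, the trivial covering $\partial M_*\to\partial N_*$ is smooth.

We check that $f\colon M_*\to N_*$ is surjective on~$\pi_1$, using a basepoint in $f^{-1}(\partial B)$. The group $\pi_1(N_*)$ is generated by $\pi_1(N\sm\inte B)$ and $\pi_1(B\cap N_*)$. The first group is $\pi_1(N)$, and it is the image of $\pi_1(M\sm f^{-1}(\inte B))=\pi_1(M)$. The second is the image of the fundamental group of the sheet over $B\cap N_*$ which contains the basepoint.

By Theorem~\ref{thm:rel}, $f|_{M_*}$ is homotopic rel boundary to a smooth simple branched covering along a closed surface $F\subset\inte N_*$. Extend it by the trivial covering $f$ over $C_0\cup f(C)$. The result is a simple branched covering $M\to N$ homotopic to~$f$. The surface $F$ is smooth in $N_*$, so it is locally flat in~$N$. \qed

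\section{Degree four: proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

The obstruction is a parity condition. It comes from a topological form of Recillas' construction for 4-fold covers of curves~\cite{Re}. For a map $p\colon M\to N$ of closed 4-manifolds, let $p_*\colon H^j(M)\to H^j(N)$ be the homomorphism defined by Poincar\'e duality.

\begin{lemma}\label{lem:parity}
Let $p\colon M\to N$ be a simple 4-fold branched covering of closed 4-manifolds along a locally flat surface, with $N$ simply connected. Then for all $x_1,\ldots,x_4\in H^1(M;\Z)$, the integer
\[
\Pi=\bigl\langle p_*(x_1x_2)\,p_*(x_3x_4)-p_*(x_1x_3)\,p_*(x_2x_4)+p_*(x_1x_4)\,p_*(x_2x_3),\,[N]\bigr\rangle
\]
is even.
\end{lemma}

\begin{proof}
Represent the classes $x_i$ by a map $a\colon M\to T^4=\R^4/\Z^4$. Count the points of each fiber of $p$ with multiplicity. Let $q\colon M_6\to N$ be the branched covering associated with the action of $\fS_4$ on two-element subsets. A point of $M_6$ over $y$ is a choice of two of the four points of the fiber over~$y$. Let $u\colon M_6\to T^4$ be the sum of the values of $a$ at the two chosen points. We compute $\deg u$ in two ways.

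Passing to the complementary pair defines an orientation preserving involution $\iota$ of~$M_6$. It is free, because no fiber consists of two double points. We have $u+u\circ\iota=s\circ q$, where $s\colon N\to T^4$ is the sum of $a$ over the whole fiber. Since $N$ is simply connected, $s$ lifts to $h\colon N\to\R^4$. The map $u'=u-\frac12h\circ q$ is homotopic to $u$ and satisfies $u'\circ\iota=-u'$. It therefore defines a section of the bundle $M_6\times_{\Z/2}T^4\to M_6/\iota$. This bundle is oriented, since $-1$ preserves the orientation of~$T^4$. The degree of $u'$ is twice the intersection number of this section with the zero section. So $\deg u$ is even.

Next let $\hat p\colon\hat M\to N$ be the 24-fold branched covering associated with the regular action of~$\fS_4$. It has four projections $r_k\colon\hat M\to M$. We use rational coefficients, for which $\sum_kr_k^*c=\hat p^*p_*c$ for all $c\in H^*(M)$. Put $x_i^k=r_k^*x_i$, and consider
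\[
\Omega=\sum_{k<l}\;\prod_{i=1}^4(x_i^k+x_i^l).
\]
Each of the six terms is the pullback of $u^*(\text{orientation class})$ under a degree four map $\hat M\to M_6$. Hence $\langle\Omega,[\hat M]\rangle=24\deg u$.

Now sum over all ordered pairs $(k,l)$, subtract the terms with $k=l$, and divide by two. In the expansion, the terms in which all four factors have the same superscript contribute $\frac12(8-16)\sum_kx_1^kx_2^kx_3^kx_4^k$. The terms which separate one factor from the other three contain $\sum_kx_i^k=\hat p^*p_*x_i$, and this vanishes since $H^1(N)=0$. The terms which separate the factors into two pairs give the pullback of the class defining~$\Pi$. Thus
\[
\deg u=-4\langle x_1x_2x_3x_4,[M]\rangle+\Pi .
\]
It follows that $\Pi$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $M=T^4\#2\CP^2$. Let $x_1,\ldots,x_4$ be an oriented basis of $H^1(T^4)$, and let $e_1,e_2$ generate $H^2$ of the two copies of~$\CP^2$. The class
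\[
c=x_1x_2+x_3x_4+e_1+e_2
\]
has square~$4$. Since $M$ is 4-dimensional, $c$ is the pullback of a generator $e\in H^2(\CP^2)$ under a map $f\colon M\to\CP^2$, which has degree four. We have $f_*(x_ix_j)=\langle x_ix_jc,[M]\rangle\,e$. So $f_*(x_1x_2)=f_*(x_3x_4)=e$, and $f_*(x_ix_j)=0$ for the other pairs $i<j$. This gives $\Pi=1$, and Lemma~\ref{lem:parity} completes the proof.
\end{proof}

\begin{remark}
For $d=4$, the theorem of Piergallini and Zuddas quoted in Theorem~\ref{thm:ext}(3) holds if the branch surface is allowed transverse double points. All our other steps work for $d=4$. So Theorem~\ref{thm:smooth} and the existence part of Theorem~\ref{thm:top} hold in degree four with such immersed branch surfaces. Theorem~\ref{thm:sharp} shows that the double points cannot always be removed.
\end{remark}

\section{Proofs of Corollaries~\ref{cor:sphere}, \ref{cor:exotic}, \ref{cor:stab} and~\ref{cor:forms}}\label{sec:cor}

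\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
Every closed oriented 4-manifold has a degree five map to~$S^4$. So (1) implies (3) by Theorem~\ref{thm:top}. Clearly (3) implies (2), and (2) implies (1) by~\eqref{eq:ks}. A branched cover of a smooth manifold along a smooth surface is smoothable. The converse in the last sentence of the corollary follows from Theorem~\ref{thm:smooth}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exotic}]
By Wall's theorem~\cite{Wa}, $X_0$ and $X_1$ are smoothly $h$-cobordant. The cork theorem~\cite{CFHS,Ma}, with the addenda in~\cite{Ki}, gives smooth decompositions $X_i=Z\cup A_i$ with the following properties. The $A_i$ are compact and contractible, they have the same boundary, and $\Sigma_i=A_i\cup_\partial(-A_0)$ is diffeomorphic to $S^4$ for $i=0,1$.

The boundary of $M=Z\#4(-A_0)$ consists of five copies of $\partial(-A_0)$. Since $A_0$ is contractible, the trivial covering of the boundary extends to a $\pi_1$-surjective map $M\to-A_0$ of degree five. By Theorem~\ref{thm:rel}, we may take this map to be a smooth simple covering branched along a closed surface~$F$. Attach $A_i$ to the base and five copies of $A_i$ to the total space. We obtain coverings
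\[
X_i\cong X_i\#4\Sigma_i\longrightarrow\Sigma_i\cong S^4 .
\]
Let $F_i\subset S^4$ be the image of~$F$.

By Freedman's theorem, $A_0$ and $A_1$ are homeomorphic rel boundary. This gives an orientation preserving homeomorphism $\Sigma_0\to\Sigma_1$ which is the identity on the common piece~$-A_0$. It carries $F_0$ to $F_1$ and respects the monodromies. Every orientation preserving homeomorphism of $S^4$ is isotopic to the identity~\cite{FQ}, which gives the required isotopy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stab}]
The spin bordism groups in degrees $1$, $2$ and $3$ are $\Z/2$, $\Z/2$ and~$0$. By the Atiyah--Hirzebruch spectral sequence, $4[N]$, and hence $8[N]$, is represented by a map from a closed smooth spin 4-manifold~$M_0$. Taking connected sums of its components and with copies of $S^1\times S^3$, we may assume that $M_0$ is connected and that this degree eight map is surjective on~$\pi_1$.

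Let $M$ be the connected sum of $M_0$ and $2r$ copies of Freedman's $E_8$ manifold. Then $\ks(M)=0$, and $M$ has a $\pi_1$-surjective map of degree eight to~$N$. By Theorem~\ref{thm:top}, $M$ is an 8-fold branched cover of $N$ along a locally flat surface~$F$.

Suppose that $F$ is smoothable in $N\#k(S^2\times S^2)$. Then the corresponding branched cover, which is the spin manifold $M\#8k(S^2\times S^2)$, is smoothable. The theorems of Donaldson and Furuta~\cite{Fu} give $b_2\ge\frac54|\sigma|$ for closed smooth spin 4-manifolds. Thus
\[
b_2(M_0)+16r+16k\ge\tfrac54\bigl(16r-|\sigma(M_0)|\bigr).
\]
For fixed $k$, this fails when $r$ is large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:forms}]
For a $d$-fold branched covering $p$, the homomorphism $p^*$ multiplies the intersection form by~$d$, and \eqref{eq:ks} holds. Conversely, Duan and Wang~\cite{DW} show that for simply connected $N$, a degree $d$ map $M\to N$ exists whenever some homomorphism $H^2(N)\to H^2(M)$ multiplies the intersection form by~$d$. Apply Theorem~\ref{thm:top} or Theorem~\ref{thm:smooth} to such a map.
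\end{proof}

\end{document}
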